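\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\br}{\bar{r}}

\begin{document}

\title[Longtime regularity of mean curvature flow]{Longtime regularity of mean curvature flow in three-manifolds at multiplicity two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study embedded surfaces moving by mean curvature in a closed three-manifold, with no assumption of mean convexity, symmetry, or genericity. We show that singularities cannot occur at arbitrarily large times unless the flow approaches a minimal surface with multiplicity at least three. At multiplicity two, the curvature may tend to infinity, but every non-flat blow-up limit is a static catenoid. The proof treats the necks between the two sheets as vortices.
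\end{abstract}
\maketitle

\section{Introduction}

A basic question about a geometric flow with singularities is whether the singularities eventually cease. For three-dimensional Ricci flow with surgery, this was settled by Bamler \cite{Bamler}. For the mean curvature flow of a mean convex surface in a closed three-manifold, White \cite{White1} proved that the flow either disappears, or becomes smooth and converges smoothly to a stable minimal surface, with one or two sheets over each component (see also \cite{Colding-Kleiner}). The monotonicity formula of Brendle \cite{Brendle} was designed to carry this result over to flows with surgery, and this was done by Brendle and Huisken \cite{Brendle-Huisken}.

Much less is known without mean convexity. By an argument of Ilmanen \cite{Ilmanen}, every subsequential limit as $t \to \infty$ is a smooth embedded minimal surface with integer multiplicities; see Mramor and Sun \cite{Mramor-Sun}. If the multiplicity is one, then the flow is eventually smooth by Brakke's theorem. At finite time, higher multiplicity has been ruled out by Bamler and Kleiner \cite{Bamler-Kleiner} (see also \cite{Sun-Wang-Xue}), and Han \cite{Han} has excluded it at infinite time along unstable spheres. However, Chen and Sun \cite{Chen-Sun} found rotationally symmetric flows which converge with multiplicity two, and Chen \cite{Chen} realized every multiplicity. In these examples, the sheets are joined by necks which shrink as $t \to \infty$. Near such a neck the usual regularity theorems give no information. Moreover, the catenoid is unstable under the flow (cf.\ \cite{Mramor-Payne}), and the decay of $\int |H|^2$ in time average says nothing about the time scale of a neck.

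In this paper, we prove longtime regularity at multiplicity two for surfaces of any genus. We work with the admissible flows of Definition \ref{admissible}. They include the standard Brakke flows whose singularities are spherical or cylindrical.

\begin{theorem}
\label{main}
Let $\mu_t$ be an admissible mean curvature flow in a closed orientable three-manifold $N$. Suppose that $t_j \to \infty$ and $x_j \to x_\infty$, and that $\mu_{t_j}$ converges to a minimal surface whose multiplicity at $x_\infty$ is at most two. Then:
\begin{itemize}
\item[(i)] The point $(x_j,t_j)$ is regular for all large $j$.
\item[(ii)] Every limit of parabolic dilations about $(x_j,t_j)$, with factors tending to infinity, is static. It is empty, a plane, a pair of parallel (possibly equal) planes, or a catenoid.
\end{itemize}
\end{theorem}

\begin{corollary}
\label{eventually.smooth}
If every subsequential limit of an admissible flow has multiplicity at most two, then the flow is smooth after a finite time. This applies if the initial area is less than three times the area of every closed embedded minimal surface in $N$. It also applies if $N$ has negative sectional curvature and the genus is at most three.
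\end{corollary}

Since mean convex flows have limits of multiplicity at most two, this contains the longtime regularity of mean convex flows of surfaces. Theorem \ref{main} falls short of a complete answer, and we leave the case of three or more sheets open. In that case, a neck may be modelled on a Costa--Hoffman--Meeks surface, and different necks need not attract each other.

The main step is a parabolic counterpart of Schoen's characterization of the catenoid \cite{Schoen}: an eternal limit flow with two sheets and no change of topology is static. If the sheets have distance $d$ at unit scale, then each neck has radius about $d/|\log d|$ and carries an excess area of about $d^2/|\log d|$. At this order, the necks behave like Ginzburg--Landau vortices. Our clearing-out lemma and our use of the stress tensor are modelled on that theory, in particular on \cite{Jerrard-Soner} and \cite{BOS}. At the next order, a virial identity shows that the necks attract each other, so there can be only one. For minimal surfaces, the corresponding forces appear in the work of Traizet \cite{Traizet}. Finally, we compute the area of a single neck so precisely that no room is left for dissipation. The use of the normalized distance between sheets goes back to earlier work on multiplicity, e.g.\ \cite{White1}, \cite{Bamler-Kleiner}.

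In Section \ref{limit.flows}, we collect some facts about limit flows. In Section \ref{double.plane}, we describe a limit flow at scales where it is close to a double plane. In Section \ref{rigidity}, we prove the rigidity theorem in $\R^3$, and in Section \ref{Riemannian} we deduce Theorem \ref{main}.

\section{Limit flows and their dissipation}

\label{limit.flows}

A point of spacetime is regular if, near that point, the flow is empty or a smooth embedded flow of multiplicity one. A time is regular if all points at that time are regular.

\begin{definition}
\label{admissible}
An integral Brakke flow $\mu_t$, $t \geq 0$, in $N$ is admissible if the following holds.
\begin{itemize}
\item[(1)] Points of Gaussian density one are regular, and no tangent flow is a plane of higher multiplicity.
\item[(2)] Almost every time is regular. The regular slices $M_t$ are orientable, and their genus is bounded by a constant $g$.
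\item[(3)] Let $K \subset N$ be a smooth open set (possibly $K=N$), and let $t_1<t_2$ be regular times. Suppose that, for $t \in [t_1,t_2]$, the flow is regular along $\partial K$ and transverse to $\partial K$. Then the genus of $M_{t_2} \cap K$ is at most that of $M_{t_1} \cap K$. Moreover, boundary curves in different components of $M_{t_1} \cap \bar{K}$ stay in different components.
\end{itemize}
\end{definition}

These conditions hold for unit-regular cyclic flows of closed orientable surfaces whose singularities are spheres and cylinders of multiplicity one. The assertion about the genus is proved in \cite{White3}, and the one about components follows from the avoidance principle. In particular, they hold for mean convex flows, and for the flow of any embedded two-sphere in a Riemannian three-sphere (\cite{Han}, Proposition 2.2). The definition allows other singularities as well.

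We write $H$ for the mean curvature vector, and define the dissipation measure $\delta$ on spacetime by
\begin{equation}
\label{dissipation}
\int \varphi \, d\delta = \iint (\partial_t \varphi + \langle H,\nabla \varphi \rangle) \, d\mu_t \, dt.
\end{equation}
Brakke's inequality says that $\delta \geq |H|^2 \, d\mu_t \, dt$. The total mass of $\delta$ is finite, so $\delta(N \times [t,\infty)) \to 0$ as $t \to \infty$. If a sequence of Brakke flows converges, then so do the dissipation measures. A flow with $\delta=0$ is static. We put $P_R = B_R \times (-R^2,R^2)$.

We fix a sequence $(x_j,t_j)$ as in Theorem \ref{main}. Let $\F$ be the set of all eternal flows in $\R^3$ which arise, along a subsequence, as limits of dilations about points whose distance from $(x_j,t_j)$ tends to $0$, with factors tending to infinity. The set $\F$ is compact, and it is invariant under translations and dilations. Its elements are integral Brakke flows for which points of density one are regular. By the monotonicity formula and the assumption on the multiplicity, they have entropy at most $2$.

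We will use the following results from \cite{Ilmanen}, \cite{Simon}, and \cite{Muller-Sverak}.

\begin{lemma}
\label{known}
Let $\Sigma_i$ be properly embedded surfaces in $B_2$, with respect to metrics which converge smoothly to the Euclidean one. Suppose that the genus, the area ratios, and $\int |H|^2$ are bounded.
\begin{itemize}
\item[(a)] The integral $\int_{\Sigma_i \cap B_1} |A|^2$ is bounded in terms of these bounds.
\item[(b)] If $H \to 0$ or $H+\frac{1}{2} x^\perp \to 0$ in $L^2$, then a subsequence converges to a smooth embedded minimal surface or self-shrinker, with integer multiplicities.
\item[(c)] If $\int |A|^2$ is less than a small constant $\eta_0$, then, in a smaller ball, $\Sigma_i$ is a union of discs. These have conformal parametrizations whose logarithmic conformal factors and $W^{2,2}$-norms are bounded.
\end{itemize}
\end{lemma}

\begin{lemma}
\label{static}
If $X \in \F$ has no dissipation, then $X$ is one of the flows listed in Theorem \ref{main}(ii). Moreover, there exists $\varepsilon_1 \in (0,1)$ with the following property. Let $Y$ be a tangent flow or a blow-down of an element of $\F$, or a tangent flow of $\mu_t$ of entropy at most $3$. Then either $Y$ is supported in a plane for $t<0$, or $\delta(P_1) \geq 2\varepsilon_1$.
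\end{lemma}

\textbf{Proof.}
In the first case, we choose approximating slices with $H \to 0$ in $L^2_{\rm loc}$. By Lemma \ref{known}, $X$ is a smooth embedded minimal surface of finite total curvature. It has at most two ends, counted with multiplicity. By Schoen's theorem \cite{Schoen}, it is a catenoid or a union of planes.

In the second case, the monotonicity formula and Lemma \ref{known} show that $Y_{-1}$ is a smooth embedded self-shrinker of genus at most $g$, possibly with multiplicity. The self-shrinkers with bounded genus and entropy form a compact set in the smooth topology \cite{Colding-Minicozzi}. The non-flat ones form a closed subset by Brakke's theorem, and each of them has $\delta(P_1)>0$. \\

We write $x=(y,z) \in \R^2 \times \R$. We denote by $D_R$ the disc of radius $R$ in $\R^2$, and put $Z_R = D_R \times (-R,R)$. All flows in the next two sections are close to the plane $\{z=0\}$. Functions of $y$ are tacitly multiplied by a cutoff in $z$ which equals $1$ near this plane. Let $\pi$ be the projection to $\R^2$, and let $\nu'$ be the horizontal part of the unit normal, so that $|\nu'|=|\nabla z|$. At each time, we define the measures
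\begin{gather*}
e = \pi_\# \mu - 2 \, dy, \qquad \tau = \pi_\#(|\nabla z|^2 \mu), \qquad U_k = \pi_\#(z^k \mu), \\
S = e \, {\rm id} - \pi_\#(\nu' \otimes \nu' \, \mu).
\end{gather*}
Thus, $e$ is the excess of area, $\tau$ is the tilt, and $S$ is the stress tensor. For a horizontal vector field $\xi(y)$, we have $|\langle H,\xi \rangle| \leq |H| \, |\nabla z| \, |\xi|$ and
\begin{equation}
\label{stress}
\int \langle H,\xi \rangle \, d\mu = -\int \langle D\xi,S \rangle.
\end{equation}
Hence, for $\varphi = \varphi(y)$, and for $t_1,t_2$ outside a countable set,
\begin{equation}
\label{energy}
\int \varphi \, de_{t_2} - \int \varphi \, de_{t_1} = -\int_{\R^3 \times (t_1,t_2)} \varphi \, d\delta - \int_{t_1}^{t_2} \int \langle D^2 \varphi,S \rangle \, dt.
\end{equation}
If $\varphi \geq 0$ and we drop the term with $\delta$, the resulting inequality holds for all $t_1<t_2$. Next, we apply (\ref{dissipation}) to $\varphi(y,t) \, z^k$, where $k \in \{1,2\}$, and integrate by parts. This gives
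\begin{equation}
\label{heat}
\begin{aligned}
&\iint \big[ (\partial_t \varphi+\Delta \varphi) \, z^k - k(k-1) \, \varphi \, |\nabla z|^2 \big] \, d\mu \, dt \\
&= \iint z^k \, \big[ D^2\varphi(\nu',\nu') - 2 \langle H,\nabla \varphi \rangle \big] \, d\mu \, dt + \int \varphi \, z^k \, d\delta.
\end{aligned}
\end{equation}
In other words, $(\partial_t-\Delta) U_1 = 0$ and $(\partial_t-\Delta) U_2 = -2\tau$, up to errors of size $\sup |z|^k \cdot \E$, where
\[\E(R) = R^{-2} \int_{-R^2}^{R^2} \tau_t(D_R) \, dt + \delta(P_R).\]
Finally, let $W = \int |H|^2 \, d\mu$, where the integral is taken over a fixed ball. The first variation formula for $z^k \xi$ gives, in the sense of distributions,
\begin{equation}
\label{gradient}
\nabla U_k = k \, \pi_\#(z^{k-1} \, \nabla z \, \mu) + O \big( \sup |z|^k \, (\tau+\sqrt{W\tau}) \big).
\end{equation}
Here and below, $\tau$ inside an estimate denotes the mass of a fixed disc, which we may enlarge by a bounded factor from one step to the next.

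\section{Behavior of a limit flow near a double plane}

\label{double.plane}

We begin with a single surface.

\begin{lemma}
\label{slice}
Let $\Sigma_i$ be properly embedded surfaces in $B_4$ with genus at most $g$. Suppose that they converge to $\{z=0\}$ with multiplicity two, and that $W \to 0$. After passing to a subsequence, there is a set $F$ with at most $C$ elements such that, over each closed disc in $D_3 \setminus F$, the surface $\Sigma_i$ consists of two sheets on which $\int |A|^2 \to 0$. Moreover:
\begin{itemize}
\item[(a)] If $|z| \leq d$, then $\tau(D_3) \leq C \, (d^2+d\sqrt{W})$.
\item[(b)] We have $|\int \varphi \, de| \leq C \, \|\varphi\|_{C^2} \, (\tau+\sqrt{W\tau})$. Over a disc in $D_3 \setminus F$, we have $0 \leq e \leq C\tau$ in the sense of mass, where $\tau$ is taken on a slightly larger disc.
\item[(c)] If $\tau+W \leq C\lambda^2$, then, on each sheet, a subsequence of $(z-{\rm const})/\lambda$ converges locally uniformly and in $H^1_{\rm loc}$ to a function $w \in H^2_{\rm loc}$. The function $\Delta w$ is the weak limit of $\langle H,e_3 \rangle/\lambda$.
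\end{itemize}
The estimate (a) holds for any integral varifold with $H \in L^2$ and bounded area.
\end{lemma}

\textbf{Proof.}
Let $F$ be the set of points at which $\int |A|^2$ concentrates by at least $\frac{1}{2}\eta_0$. Away from $F$, we use the parametrizations $f$ of Lemma \ref{known}(c). Since $\Delta f = e^{2u} H$, where $e^u$ is the conformal factor, they converge strongly in $W^{2,2}_{\rm loc}$. Each disc converges with multiplicity one, so there are two of them. The third component of this equation gives (c). The estimate (a) follows by testing $\Delta z = \langle H,e_3 \rangle$ with $\varphi^2 z$.

On a sheet, let $n$ be the vertical component of the normal, oriented so that $n \to 1$. The projection has degree one, so $e = \pi_\#((1-n) \mu)$. Applying the Sobolev inequality to a truncation of $n$, we find
\[\mu(\{n<0\}) \leq C \, \mu(\{0<n<\tfrac{1}{2}\}) \int |A|^2 \leq C\tau.\]
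Hence, $\int (1-n) \leq C\tau$, which is the local part of (b). For general $\varphi$, we choose $\varphi_0$ with the same integral, supported in a disc of definite size away from $F$. We write $\varphi-\varphi_0 = {\rm div} \, \xi$ and apply (\ref{stress}). \\

In the rest of this section, $X \in \F$ is a fixed flow with the following property.
\begin{itemize}
\item[(H)] Every blow-down of $X$ is a static plane of multiplicity two, and the Gaussian density of $X$ is less than $2$ at every point.
\end{itemize}
A sequence $X_i$ of translations and dilations of $X$ is called flat if, for every sequence $\lambda_i \geq 1$, the flows $\lambda_i^{-1} X_i$ subconverge to a static double plane through the origin. These flows then form a flat sequence as well. Consequently, an estimate which is valid for all flat sequences holds uniformly at all scales $R \geq 1$. We usually omit the index $i$, and pass to subsequences without comment.

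We define
\[\W(t) = \sup_{0<\rho \leq 1} \rho^{-2} \, \delta(B \times (t-\rho^2,t+\rho^2)),\]
where $B$ is a fixed ball. By the maximal inequality, the set $\{\W>\kappa\}$ has measure at most $C\delta/\kappa$ in a bounded interval, where $\delta$ is the dissipation in a fixed parabolic ball. If $\W(t)<\varepsilon_1$, then (H) and Lemma \ref{static} imply that $X_i$ is regular in $B$ at time $t$. In this case, the slice has genus at most $g$, and $W(t) \leq \W(t)$.

\begin{lemma}
\label{height}
All blow-downs of $X$ are equal; we take them to be horizontal. Let $X_i$ be a flat sequence, and let $d$ be the oscillation of $z$ on the support of $X_i$ in $P_1$. After a vertical translation, the following holds.
\begin{itemize}
\item[(a)] For all $R \geq 1$, we have $|z| \leq C R^{1/4} d$ in $P_R$, and $\E(R) \leq C R^{1/2} d^2$.
\item[(b)] For fixed $R$, we have $\sup_{P_R} |z| = (\frac{1}{2}+o(1)) \, d$ and $\E(R) = o(d^2)$. Moreover, $U_1/d \to 0$ and $U_2/d^2 \to \frac{1}{2}$, locally uniformly in $t$.
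\end{itemize}
In particular, at each time, $z/d$ converges in measure to $\frac{1}{2}$ on half of the area, and to $-\frac{1}{2}$ on the other half.
\end{lemma}

\textbf{Proof.}
Let $\omega(R)$ be the least width of a slab which contains the support of $X_i$ in $P_R$. By (H), $\omega(R)>0$. We apply (\ref{energy}) between times $t_1<-1$ and $t_2>1$ at which $\W \leq C\delta$ and $\tau$ is bounded by a multiple of its time average. By Lemma \ref{slice}(b), there is a constant $K$ such that
\begin{equation}
\label{Caccioppoli}
\delta(P_1) \leq C \, \mathcal{T} + C \, \sqrt{\mathcal{T} \, \delta(P_K)}, \qquad \mathcal{T} = \int_{-K^2}^{K^2} \tau_t(D_K) \, dt.
\end{equation}
Using Lemma \ref{slice}(a) and enlarging $K$, we obtain
\begin{equation}
\label{iteration}
\delta(P_R) \leq \tfrac{1}{2} K^{-2} \, \delta(P_{KR}) + C \, \omega(KR)^2 \qquad \text{for all $R \geq 1$.}
\end{equation}

Let us first assume that
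\begin{equation}
\label{growth}
\omega(2^k) \leq 2^k \, \omega(1) \qquad \text{for all $k \geq 0$.}
\end{equation}
We put $d_0=\omega(1)$, and use coordinates in which the optimal slab in $P_1$ is $\{|z| \leq d_0/2\}$. Then $|z| \leq C R \log(2R) \, d_0$ in $P_R$. Since $\delta(P_R) \leq CR^2$, iterating (\ref{iteration}) gives $\delta(P_R) \leq C R^2 d_0^2$.

By (\ref{heat}) and Lemma \ref{slice}(a), the measures $U_1/d_0$ and $U_2/d_0^2$ are asymptotically equicontinuous in $t$, so we may assume that they converge at every time. For almost every $t$, we have $\W(t) = O(d_0^2)$ along a subsequence. By Lemma \ref{slice}(c), $z/d_0$ converges on the two sheets to functions $w_- \leq w_+$. They are ordered because the sheets are disjoint, and they are determined by the limits of $U_1/d_0$ and $U_2/d_0^2$. They belong to $H^1$ and have Laplacian in $L^2$ away from finitely many points, so $w_\pm \in L^2_t H^2_y$ locally. In the identity
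\[\int \varphi \, |\nabla z|^2 = -\int z \, \langle \nabla \varphi,\nabla z \rangle - \int \varphi \, z \, \langle H,e_3 \rangle,\]
small balls contribute little to the right hand side. Hence, $\tau/d_0^2$ does not concentrate, and it converges to $|\nabla w_+|^2+|\nabla w_-|^2$. By Lemma \ref{slice}(a), this convergence may be integrated in time.

Passing to the limit in (\ref{heat}), we find that $w_++w_-$ solves the heat equation, and that $v=w_+-w_-$ satisfies $\partial_t(v^2) = 2v \, \Delta v$. We differentiate $\sqrt{v^2+\epsilon}$ and let $\epsilon \to 0$. Since $\Delta v=0$ almost everywhere on $\{v=0\}$, this gives $\partial_t v = \Delta v$. Both functions have subquadratic growth on $\R^2 \times \R$, and $v \geq 0$. Therefore, $w_\pm = a \pm v/2$, where $a$ is an affine function of $y$ and $v$ is a constant.

The positive parts of the linear functions $\pm(z-d_0 a)-d_0 v/2$ are subsolutions of the heat equation on $X_i$, and they are $o(d_0)$ in $L^2$. By the mean value inequality (cf.\ \cite{Ecker}), they are $o(d_0)$ pointwise. Consequently, $\omega(R)/d_0 \to v$ for each fixed $R>0$, and $v=1$.

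We now remove the assumption (\ref{growth}). For each $i$, we have $\omega(R)/R \to 0$ as $R \to \infty$, so the analogue of (\ref{growth}) holds at arbitrarily large dyadic scales. If it holds at a scale $2^k \geq 2$ and $i$ is large, then $\omega(2^{k-1}) \geq 2^{-1/4} \omega(2^k)$ by what we have shown. Hence, it also holds at the scale $2^{k-1}$. By induction, $\omega(2^{k+1}) \leq 2^{1/4} \omega(2^k)$ for all $k \geq 0$.

The optimal slabs at the scales $2^k$ and $2^{k+1}$ make an angle of at most $C \, 2^{-k} \omega(2^k)$. These angles are summable. Thus, the blow-down is unique, and (a) holds with respect to it. If we repeat the argument in these coordinates, then $a$ has sublinear growth, so it is a constant. This gives (b), where the bound for $\delta$ follows from (\ref{Caccioppoli}). \\

For a flat sequence, we put
\[\ell = \log \frac{1}{d}, \qquad \Lambda = \frac{d^2}{\ell}, \qquad \br = \frac{d}{\ell}.\]
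A time $t$ is called good if $\W(t) \leq \ell^{-1/2}$, and bad otherwise. All times are taken in a bounded interval.

\begin{lemma}
\label{necks}
Let $\Sigma$ be the slice of $X_i$ at a good time $t_i$, over a disc whose boundary avoids $F$. Then there are points $p_1,\dots,p_k$, where $0 \leq k \leq g+1$, and radii $r_j \leq Cd$ such that $(\Sigma-p_j)/r_j$ converges smoothly to the vertical catenoid of waist radius $1$. Moreover, $|p_j-p_{j'}|/(r_j+r_{j'}) \to \infty$ for $j \neq j'$. If $r_j \ll \rho \leq 1$, then the dilations about $(p_j,t_i)$ at scale $\rho$ form a flat sequence. The surface $\Sigma$ consists of two discs joined by $k$ tubes. Finally,
\begin{align}
\label{holes} &e \geq -2 \sum_j 1_{\Delta_j} \, dy, \qquad \int d(\tfrac{1}{2}\tau-e) \leq (\pi+o(1)) \sum_j r_j^2, \\
\label{tilt} &\int \varphi^2 \, d\tau \leq 3 \int \varphi^2 \, de + O(d^3), \\
\label{flux} &\Big( \sum_j r_j \Big)^2 \leq C \, \Big( \frac{\tau}{\ell} + d \, W \Big).
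\end{align}
Here, $\Delta_j$ is the region enclosed by the projection of the $j$-th waist, and $\varphi$ is a fixed cutoff function.
\end{lemma}

\textbf{Proof.}
Since $\W(t_i) \to 0$, every blow-up limit at time $t_i$ is static. Suppose that $\int |A|^2$ concentrates at a point. We rescale at a smallest ball near that point which carries a fixed small amount of curvature. The limit cannot consist of planes, by Brakke's theorem and Lemma \ref{slice}. By Lemma \ref{static}, it is a catenoid, and the convergence is smooth. We repeat this wherever the curvature concentrates at a scale much smaller than the distance from the necks found so far. The process stops, since $\int |A|^2$ is bounded.

A blow-up limit about $p_j$ at a scale $\rho \gg r_j$ is not a smooth limit, so it is a double plane. This gives the assertion about flat sequences. By Lemma \ref{height}, these planes are horizontal. Hence, the catenoids are vertical, and $r_j \leq Cd$. Outside the catenoidal regions, $\Sigma$ consists of an upper and a lower sheet on the scale of the distance from the necks. Both sheets are almost horizontal and have small total curvature on that scale. Therefore, cutting $\Sigma$ along the waists leaves two planar domains $\Sigma_+$ and $\Sigma_-$, which contain the upper and lower sheets, respectively. Since the genus is $k-1$ if $k \geq 1$, we have $k \leq g+1$.

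Let $n$ be the Jacobian of the projection on $\Sigma_\pm$. The degree of the projection is $0$ on each $\Delta_j$, and $1$ elsewhere. Since $|\nabla z|^2=1-n^2$, we obtain
\begin{align*}
e &= \pi_\#((1-n)\mu) - 2\sum_j 1_{\Delta_j} \, dy, \\
\tfrac{1}{2}\tau-e &= 2\sum_j 1_{\Delta_j} \, dy - \tfrac{1}{2} \pi_\#((1-n)^2 \mu).
\end{align*}
On a catenoid of waist radius $r$, we have $\int (1-n)^2 = 2\pi r^2$. This gives (\ref{holes}). For $K$ large, the tilt in $B_{Kr_j}(p_j)$ is at least $r_j^2 \log K$. Hence, the term with $\Delta_j$ can be absorbed, and (\ref{tilt}) follows.

Let $\psi$ be a logarithmic cutoff which equals $1$ within distance $d^{3/4}$ of the necks and vanishes beyond distance $d^{1/2}$. Then $\int |\nabla \psi|^2 \leq C/\ell$. The flux of $\nabla z$ into $\Sigma_+$ through the $j$-th waist is $(2\pi+o(1)) \, r_j$. Testing $\Delta z = \langle H,e_3 \rangle$ with $\psi$ on $\Sigma_+$ gives (\ref{flux}). \\

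We write $y_j = \pi(p_j)$, and denote by $[y]$ the unit point mass at $y$.

\begin{lemma}
\label{concentration}
Suppose that, at a good time, we have $\Lambda+\tau+W \leq C\lambda^2$, $\nabla U_1 = o(\lambda)$, and $\nabla U_2 = o(d\lambda)$. Then, in the weak sense,
\[\tau = 2\pi d \sum_j r_j \, [y_j] + o(\lambda^2).\]
\end{lemma}

\textbf{Proof.}
By (\ref{flux}), we have $d \sum r_j \leq C\lambda\sqrt{\Lambda}$. Suppose first that $\lambda \geq cd$. Since $z/d \to \pm\frac{1}{2}$ in measure, the functions $w$ in Lemma \ref{slice}(c) are constant. As in the proof of Lemma \ref{height}, $\tau/\lambda^2$ does not concentrate. Hence, both sides are $o(\lambda^2)$.

Suppose next that $\lambda=o(d)$. Let $h_\pm$ be the mean value of $z$ on $\Sigma_\pm$ over a fixed disc without necks. Then $h_\pm = (\pm\frac{1}{2}+o(1)) \, d$, and $(z-h_\pm)/\lambda$ converges away from the necks to a function $w_\pm$. By (\ref{gradient}) and our assumptions, $\nabla(w_++w_-)=0$ and $\nabla(w_+-w_-)=0$. Thus, $w_\pm=0$.

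We apply the Michael--Simon inequality with boundary term (cf.\ \cite{Michael-Simon}) to the square of $\chi \, (z-h_\pm)$ on $\Sigma_\pm$, where $\chi$ is a cutoff. The waists contribute $O(d^3)$, and the mean curvature term can be absorbed. Hence, $(z-h_\pm)/\lambda$ is bounded in $L^4(\Sigma_\pm)$, and so it converges to $0$ in $L^2(\Sigma_\pm)$. Testing the equation for $z$ with $\varphi \, (z-h_\pm)$ gives
\[\int_{\Sigma_\pm} \varphi \, |\nabla z|^2 = \pm 2\pi \sum_j r_j \, \varphi(y_j) \, (h_\pm-z(p_j)) + o(\lambda^2).\]
The assertion follows by adding these identities. \\

In the following, $\Gamma$ denotes the heat kernel on $\R^2$.

\begin{lemma}
\label{Duhamel}
Suppose that $\Lambda \leq \lambda^2 = o(d^2)$, and that $\E(R) \leq C R^{3/4} \lambda^2$ for all $R \geq 1$. Then, weakly in $y$ and locally uniformly in $t$,
\[\nabla U_1 = o(\lambda^2/d), \qquad \nabla U_2 = -2\int_{-\infty}^t \nabla \Gamma(t-s) * \tau_s \, ds + o(\lambda^2).\]
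Here, $\tau$ is cut off outside $P_{\ell^4}$, and the part of $\tau$ outside $P_R$ contributes $O(R^{-1/4} \lambda^2)$. In particular, $\nabla U_2 = O(\lambda^2)$.
\end{lemma}

\textbf{Proof.}
We test (\ref{heat}) with the backward heat evolution of the divergence of a test field, cut off at scale $\ell^4$. At parabolic distance $R$, this function is $O(R^{-3})$, with corresponding bounds for its derivatives. By Lemma \ref{height}(a), the cutoff contributes $O(\ell^{-4} (\ell d)^k)$. The part of $\tau$ at distance about $R$ contributes $O(R^{-1} \E(R))$. The right hand side of (\ref{heat}) contributes $O(d^k \lambda^2)$ in total. \\

\begin{proposition}
\label{energy.bound}
There is a constant $C$ such that, for every flat sequence, $\E(1) \leq C\Lambda$ for large $i$. Consequently, $\E(R) \leq C R^{1/2} \Lambda$ for all $R \geq 1$, and $\limsup \E(R)/\Lambda \leq C$ for each fixed $R$.
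\end{proposition}

\textbf{Proof.}
By Lemma \ref{height}, the quantity corresponding to $\Lambda$ at scale $R$ is at most $CR^{1/2}\Lambda$, and it is $(1+o(1)) \Lambda$ for fixed $R$. Hence, it suffices to prove the first assertion. Suppose that $\E(1)/\Lambda \to \infty$. After rescaling at a radius which almost maximizes $R^{-3/4} \E(R)$, we may assume that $\lambda^2 := \E(1) \gg \Lambda$ and $\E(R) \leq 2R^{3/4} \lambda^2$ for all $R \geq 1$. By Lemma \ref{height}, $\lambda=o(d)$, so Lemma \ref{Duhamel} applies.

Let $\lambda_t^2 = \lambda^2+\tau_t+W(t)$. By Lemma \ref{concentration} and (\ref{flux}), the tilt of a fixed disc is at most $o(\lambda_t^2)+C\lambda_t\sqrt{\Lambda}$, uniformly at good times. The bad times have measure $O(\lambda^2 \ell^{1/2})$. By Lemma \ref{slice}(a), they contribute $o(\lambda^2)$ to the integral of $\tau$. Thus, $\mathcal{T}=o(\lambda^2)$. By (\ref{Caccioppoli}), $\E(1)=o(\lambda^2)$. This is a contradiction. \\

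In particular, the bad times have measure $O(d^2 \ell^{-1/2})$. By (\ref{energy}) and Lemma \ref{slice}(b), we have $\int \varphi \, de_t = O(\Lambda)$ at all times. By (\ref{tilt}), $\tau_t = O(\Lambda)$ at all good times.

\begin{proposition}
\label{vortices}
There are constants $c_0,C>0$ with the following property. For each flat sequence, after passing to a subsequence, there is a non-increasing family $m_t$ of finite sums of point masses, of total mass at most $C$, such that $e_t/\Lambda \to m_t$ for almost every $t$, and $\tau/\Lambda \to 2m$ in spacetime. Moreover:
\begin{itemize}
\item[(a)] If $m_{t-}(\{y\})<c_0$, then, near $(y,t)$, the flow $X_i$ consists of two smooth graphs for large $i$.
\item[(b)] Suppose that $t_i \to t$ and $\W(t_i)=O(\Lambda)$. Then each neck at time $t_i$ converges to an atom of $m_t$. Each atom $y$ has mass at least $c_0$, and
\[\sum_{y_j \to y} r_j = \Big( \frac{m_t(\{y\})}{\pi}+o(1) \Big) \, \br.\]
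\end{itemize}
\end{proposition}

\textbf{Proof.}
Consider times with $\W=O(\Lambda)$. By Lemmas \ref{Duhamel} and \ref{concentration}, $\tau/\Lambda$ converges to a sum of point masses. By Lemma \ref{slice}(b), (\ref{holes}), and (\ref{flux}), the same is true for $e/\Lambda$, hence for $S/\Lambda$. By (\ref{stress}), the divergence of $S/\Lambda$ is a bounded measure. This forces $S/\Lambda \to 0$. Taking the trace, we obtain $\tau = 2e+o(\Lambda)$.

Since $S=O(\Lambda)$ at good times and the bad times are negligible, we have $S/\Lambda \to 0$ in $L^1$ with respect to $t$. By (\ref{energy}), the function $t \mapsto \Lambda^{-1} \int \varphi \, de_t$ is non-increasing up to an error $o(1)$ for each $\varphi \geq 0$. This gives the family $m_t$. The bound for the mass follows from Proposition \ref{energy.bound}.

To prove (a), we choose a cutoff $\chi$ around $y$ such that $\int \chi \, d\tau \leq 3c_0 \Lambda$ at all good times near $t$. This is possible by (\ref{tilt}). Suppose that the support of $X_i$ contains a point near $(y,t)$ with $|z| \leq d/4$. Let $f \geq 0$ be a smooth function with support in $(-\frac{1}{3},\frac{1}{3})$ which equals $1$ on $[-\frac{1}{4},\frac{1}{4}]$. We apply the weighted monotonicity formula (cf.\ \cite{Ecker}) to $\chi \, f(z/d)$, using the backward heat kernel $\varrho_s$ centered at that point. By Lemma \ref{height}(b), the initial term and the terms involving derivatives of $\chi$ tend to $0$. Hence, for a fixed small $s_0$,
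\[1 \leq o(1) + C \, d^{-2} \int_0^{s_0} \int \chi \, |\nabla z|^2 \, \varrho_s \, d\mu \, ds.\]
The inner integral is always at most $2$, and at good times it is at most $c_0\Lambda/s$. We use the first bound for $s \leq c_0 d^2$ and at bad times, and the second bound otherwise. Since $\Lambda \ell=d^2$, we obtain $1 \leq o(1)+Cc_0$. This is impossible if $c_0$ is small. Thus, near $(y,t)$, the flow splits into a part with $z>0$ and a part with $z<0$. Each part converges to a plane with multiplicity one, so (a) follows from the local regularity theorem \cite{Brakke}, \cite{White2}.

Under the assumptions of (b), the dissipation between the times $t_i$ and $t'$ is $O(\Lambda \, |t_i-t'|)$. Hence, $m$ is continuous at $t$, and $e_{t_i}/\Lambda \to m_t$. The assertion now follows from (a) and Lemma \ref{concentration}. \\

\section{A rigidity theorem for eternal flows in $\R^3$}

\label{rigidity}

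In this section, we assume that $X \in \F$ satisfies (H), and that its topology does not change in the following sense.
\begin{itemize}
\item[(T)] Let $R \geq 1$, $\rho<R$, and $-R^2<t_1<t_2<R^2$. Let $G \subset D_R$ be a connected open set of area at least $R^2$ which contains $\partial D_\rho$. Suppose that, for $t \in [t_1,t_2]$, the flow $X$ consists of two smooth graphs over $G$ with $|z|<\rho$. Suppose also that $X$ is regular in $Z_\rho$ at the times $t_1$ and $t_2$. Then $X_{t_1} \cap Z_\rho$ and $X_{t_2} \cap Z_\rho$ have the same genus, and the two boundary curves lie in the same component at both times or at neither.
\end{itemize}
We consider the flat sequences $X_i=R_i^{-1}X$, where $R_i \to \infty$. When we work with $X$ itself, $d(R)$ denotes the oscillation of $z$ in $P_R$, and $\br(R) = d(R)/\log(R/d(R))$.

\begin{lemma}
\label{far.field}
Either $X$ is a pair of static planes, or the following holds. There is an integer $k_0 \geq 1$ such that $X_i$ has exactly $k_0$ necks in $Z_1$ at good times. We have $m_t = m(t) \, [0]$, where $c_0 \leq m(t) \leq C$. Over compact subsets of $(\R^2 \setminus \{0\}) \times \R$, the flow $X_i$ consists of the graphs of functions $u_-<u_+$, and
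\begin{equation}
\label{potential}
\frac{\nabla u_\pm}{\br} \to \mp 2 \int_{-\infty}^t m(s) \, \nabla \Gamma(y,t-s) \, ds
\end{equation}
smoothly. If $m$ is constant, then the limit equals $\pm \frac{m}{\pi} \, \frac{y}{|y|^2}$.
\end{lemma}

\textbf{Proof.}
By Proposition \ref{vortices}, a flat sequence is smooth, on any bounded time interval, outside small neighborhoods of finitely many fixed points. Hence, for large $k$, there is a radius $\rho_k \in [4^k,2 \cdot 4^k]$ such that (T) applies to $Z_{\rho_k}$ for $|t| \leq 16^{k+4}$. Thus, the number $n_k$ of necks in $Z_{\rho_k}$ is the same at all good times in this interval. Comparing two consecutive cylinders at a common good time gives $n_k \leq n_{k+1} \leq g+1$. Therefore, $n_k$ is equal to a constant $k_0$ for large $k$.

Suppose that $m_t$ has an atom $y_0 \neq 0$. We apply (T) to two cylinders whose radii are slightly smaller and slightly larger than $|y_0|$. It follows that there is a neck between them at all good times in any given bounded interval, for large $i$. This contradicts the fact that $n_k$ is eventually constant. Hence, $m_t = m(t) \, [0]$. If $k_0=0$, then $m=0$. In this case, $X_i$ consists of two graphs in $P_1$ whose curvature tends to $0$, so $X$ is a pair of static planes. If $k_0 \geq 1$, then (T) and Proposition \ref{vortices}(b) give $m(t) \geq c_0$.

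By Lemma \ref{Duhamel}, $\nabla U_1/\br \to 0$, and $\nabla U_2/\Lambda$ converges to $-4\int m(s) \, \nabla \Gamma \, ds$. Away from the origin, we have $U_k = u_+^k+u_-^k+O(d^3)$, and $\nabla u_\pm = O(\sqrt{\Lambda})$ together with all derivatives. By interior estimates for the heat equation, the convergence is smooth there. Since $(u_+-u_-)^2 = 2(u_+^2+u_-^2)-(u_++u_-)^2$ and $u_+-u_- = (1+o(1)) \, d$, we obtain (\ref{potential}). \\

From now on, we assume that $k_0 \geq 1$. Since Lemma \ref{far.field} applies to every sequence $R_i \to \infty$, the slice $X_0$ consists of two graphs outside a bounded set, and
\begin{equation}
\label{decay}
|\nabla u_\pm| \leq C \, \br(|y|)/|y| \qquad \text{on $X_0$.}
\end{equation}

We return to the flows $X_i$. Let $\psi = \frac{1}{2} \, \chi \, |y|^2$, where $\chi$ is a cutoff which equals $1$ on $D_1$ and is supported in $D_2$. Let $\mathcal{G} = (\frac{1}{2}\tau-e)(D_{1/2})$. On $D_{1/2}$, we have $-\langle D^2\psi,S \rangle = \tau-2e$. Outside $D_{1/2}$, we have
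\[S = \sum_\pm \Big( \frac{1}{2} \, |\nabla u_\pm|^2 \, {\rm id} - \nabla u_\pm \otimes \nabla u_\pm \Big) + O(\br^4).\]
If $\nabla u_\pm = \pm a \, y/|y|^2$, then this sum is divergence-free, and we can integrate by parts. Therefore, for each $a=O(\br)$,
\begin{equation}
\label{virial}
-\int \langle D^2\psi,S \rangle = 2\mathcal{G} - 2\pi a^2 + O \Big( \br \sup_{\frac{1}{2} \leq |y| \leq 2} \Big| \nabla u_\pm \mp \frac{a \, y}{|y|^2} \Big| + \br^4 \Big).
\end{equation}

\begin{lemma}
\label{one.neck}
We have $k_0=1$.
\end{lemma}

\textbf{Proof.}
Suppose that $k_0 \geq 2$. We first show that, at times with $\W=O(\Lambda)$, two of the radii $r_j$ are at least $c \, \br$, where $c>0$ is a fixed constant. Let $r_1$ be the largest radius. By Proposition \ref{vortices}(b), $r_1 \geq c \, \br$. We rescale about $p_1$ at the scale $s=|p_1-p_2|$. By Lemma \ref{necks}, this gives a flat sequence. By Lemma \ref{height}(a), its parameter $d'$ satisfies $d' \geq c \, s^{-3/4} d \geq c \, d$. Hence, $\W=O(\Lambda')$ for the new sequence, and we can apply Proposition \ref{vortices}(b) to it. The first two necks converge to different atoms, whose masses lie between $c_0$ and $C$. Therefore, some neck other than the first has radius at least $c \, r_1$. This proves the claim.

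Let $\Phi(t) = \int \psi \, de_t$. We have $\br(\rho) \leq C \, (1+\log(R/\rho)) \, \br(R)$ for large $\rho \leq R$, and $R \, \br(R) \to \infty$. Summing (\ref{decay}) over dyadic annuli, we obtain $\Phi(0) \leq C\br^2$. On the other hand, (\ref{holes}) and (\ref{flux}) give $\Phi(t) \geq -C\br^2$ at times with $\W=O(\Lambda)$.

Let $m_\infty = \lim_{t \to \infty} m(t)$. We apply (\ref{virial}) with $a = m_\infty \br/\pi$. By (\ref{holes}), (\ref{potential}), and Proposition \ref{vortices}(b), at times with $\W \leq K\Lambda$ we have
\begin{align*}
-\int \langle D^2\psi,S \rangle &\leq 2\pi \sum_j r_j^2 - 2\pi \Big( \sum_j r_j \Big)^2 + (\eta(t)+o(1)) \, \br^2 \\
&\leq (-c+\eta(t)+o(1)) \, \br^2.
\end{align*}
Here, $\eta$ is a bounded function with $\eta(t) \to 0$ as $t \to \infty$.

The other good times in $[0,2T]$ have measure at most $C(T)/K$. At these times, $\mathcal{G} \leq C(\br^2+d \, W)$ by (\ref{holes}) and (\ref{flux}), and the integral of $d \, W$ is $o(\br^2)$. At bad times, we have $\mathcal{G} \leq C(d^2+d\sqrt{W})$, which contributes $O(d^2 \Lambda \ell^{1/2}+d \, \Lambda \ell^{1/4}) = o(\br^2)$. We now choose $t \in (T,2T)$ with $\W(t)=O(\Lambda)$, and use (\ref{energy}). Letting $i \to \infty$ and then $K \to \infty$, we obtain
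\[-C \leq C - c \, T + \int_0^{2T} |\eta(t)| \, dt.\]
This is impossible if $T$ is large. \\

We next compute the area of a slice with a single neck.

\begin{lemma}
\label{area}
We have $m \equiv \frac{\pi}{2}$. Moreover, consider a time with $\W=O(\Lambda)$, and let $h$ be the mean value of $u_+-u_-$ on $\partial D_1$. Then
\[e(D_1) = \frac{\pi h^2}{2\log(4/\br)} - \frac{\pi}{4} \, \br^2 + o(\br^2+W).\]
\end{lemma}

\textbf{Proof.}
The part $\Sigma$ of the slice over $D_1$ is an annulus. Let $r$ be the radius of its neck, and let $\rho=|y-y_1|$. We write $\Sigma$ conformally as $[-\frac{L}{2},\frac{L}{2}] \times S^1$, with coordinates $(s,\theta)$.

We first claim that
\begin{equation}
\label{modulus}
L = 2\log(2/r)+o(1), \qquad \int_\Sigma \big( |\nabla s|-\rho^{-1} \big)^2 = o(1).
\end{equation}
To see this, we use the metric $\rho^{-1} |dx|$ on $\Sigma$. On an exact catenoid, this is the flat metric of the cylinder. Every non-contractible loop in $\Sigma$ winds around the axis, so its length is at least $2\pi$. Every curve which joins the two boundary components has length at least $2\log(2/r)-o(1)$. This follows from the smooth convergence to the catenoid for $\rho \leq Kr$, and from the inequality $|dx| \geq |d\rho|$ for $\rho \geq Kr$.

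Let $K$ be large. By Lemmas \ref{height} and \ref{necks}, the oscillation of $z$ at a scale $\rho \geq Kr$ is at most $C \, (\rho/r)^{1/4} \, r$. By Lemma \ref{slice}, the excess of the dyadic annulus at that scale is at most $C \, (\rho/r)^{1/2} \, r^2+C\rho^2 W$. Hence,
\[0 \leq \int_{\{\rho \geq Kr\}} \rho^{-2} \, de \leq C K^{-3/2} + C \, \ell \, W.\]
Since $\ell \, W \to 0$, the area of $\Sigma$ in our metric is $\mathcal{A} = 4\pi\log(2/r)+o(1)$. The two extremal length inequalities for an annulus give
\[\frac{(2\log(2/r)-o(1))^2}{\mathcal{A}} \leq \frac{L}{2\pi} \leq \frac{\mathcal{A}}{4\pi^2}.\]
This proves the first part of (\ref{modulus}). The second part follows, because $\int |\nabla s|^2 = 2\pi L$, $\int \rho^{-2} = 2\pi L+o(1)$, and $\int |\nabla s| \, \rho^{-1} \geq 2\pi L$.

We now write $z=z_0+z_1+z_2$. Here, $z_0$ is the affine function of $s$ whose boundary values are the mean values of $u_\pm$ on $\partial D_1$. The function $z_1$ is harmonic, and $z_2$ vanishes on the boundary. The limit in (\ref{potential}) is radial, so the boundary values of $z_1$ are $o(\br)$ in $C^1$. Hence, $\|\nabla z_1\|_2 = o(\br)$ and $\int \langle \nabla z_0,\nabla z_1 \rangle = o(\br^2)$. The function $z_2$ is orthogonal to $z_0$ and $z_1$ in the Dirichlet norm. We have $\|\nabla z_2\|_2^2 \leq \int |z_2| \, |H|$, and the Michael--Simon inequality gives $\|z_2\|_4 \leq C \, \|\nabla z_2\|_2$. Therefore, for each fixed $\epsilon>0$,
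\begin{equation}
\label{remainder}
\|\nabla z_2\|_2 \leq C\sqrt{\epsilon \, W} + C \, \|H\|_{L^2(\Sigma \setminus Z_\epsilon)}.
\end{equation}
The last term is $O(\br)$ by (\ref{potential}). Consequently, $\tau(D_1) = 2\pi h^2/L+o(\Lambda)$. Since $h=(1+o(1)) \, d$ and $L=(2+o(1)) \, \ell$, we conclude that $m \equiv \frac{\pi}{2}$. This gives $r=(\frac{1}{2}+o(1)) \, \br$ and $L=2\log(4/\br)+o(1)$. Moreover, away from the origin,
\begin{equation}
\label{static.far.field}
\nabla u_\pm = \pm\frac{\br}{2} \, \frac{y}{|y|^2}+o(\br), \qquad \partial_t u_\pm = o(\br), \qquad H=o(\br).
\end{equation}
Returning to (\ref{remainder}), we find $\|\nabla z_2\|_2 = o(\br+\sqrt{W})$. Hence,
\[\tau(D_1) = \frac{\pi h^2}{\log(4/\br)}+o(\br^2+W).\]

It remains to compute $\mathcal{G}$. We use (\ref{stress}) and (\ref{virial}) with $a=\br/2$, and with $\psi$ centered at $y_1$. Since $y_1 \to 0$, this gives
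\[2\mathcal{G} - \frac{\pi}{2} \, \br^2 = \int \langle H,\nabla\psi \rangle + o(\br^2).\]
The region outside $Z_\epsilon$ contributes $o(\br^2)$ to the integral. The region inside contributes at most $\sqrt{W} \, \|\rho \, \nabla z\|_{L^2(\Sigma \cap Z_\epsilon)}$. By (\ref{modulus}), we have $\|\rho \, \nabla s\|_{L^2(\Sigma \cap Z_\epsilon)} \leq C\epsilon+o(1)$, so
\[\|\rho \, \nabla z\|_{L^2(\Sigma \cap Z_\epsilon)} \leq C\epsilon \, \br + o(\br+\sqrt{W}).\]
Since $\epsilon$ is arbitrary, $\mathcal{G} = \frac{\pi}{4} \br^2+o(\br^2+W)$. Finally, $e(D_1) = \frac{1}{2}\tau(D_1)-\mathcal{G}+O(\br^4)$. This completes the proof. \\

\begin{theorem}
\label{Liouville}
If $X \in \F$ satisfies (H) and (T), then $X$ has no dissipation.
\end{theorem}

\textbf{Proof.}
We may assume that $k_0=1$. We choose times $t_1 \in (-2,-1)$ and $t_2 \in (1,2)$ at which $\W \leq C \, \delta(P_K)$, where $K$ is a fixed constant. By (\ref{static.far.field}), the values of $h$ at these times differ by $o(\br)$. Since $h/\ell=O(\br)$, Lemma \ref{area} gives
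\[e_{t_1}(D_1)-e_{t_2}(D_1) = o(\br^2+\delta(P_K)).\]
We apply (\ref{energy}) with the cutoff $\chi$. By (\ref{static.far.field}), the annulus $D_2 \setminus D_1$ contributes $o(\br^2)$. Hence, $\delta(P_1) = o(\br^2+\delta(P_K))$.

We now return to the flow $X$, and put $q(R) = \delta(P_R)/\br(R)^2$. Since $\br(KR)/\br(R) \to 1$, we have shown that $q(R) \leq o(1) \, (1+q(KR))$ as $R \to \infty$. By Proposition \ref{energy.bound}, $q(R) \leq C\log R$. Iterating the first inequality, we conclude that $q(R) \to 0$. Therefore, it suffices to show that $\br(R)$ does not tend to infinity.

Suppose that $\br=\br(R) \to \infty$. We estimate the excess of $X_0$ in two ways. Let $h$ be the mean distance between the two graphs over $\partial D_R$. We use (\ref{energy}) between a suitable time $t_1 \in (-2R^2,-R^2)$ and the time $0$. Since $q \to 0$, Lemma \ref{area} and (\ref{static.far.field}) give
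\begin{equation}
\label{upper}
e_0(D_R) \leq \frac{\pi h^2}{2\log(4R/\br)} - \frac{\pi}{4} \, \br^2 + o(\br^2).
\end{equation}
On the other hand, (H) implies $e_0(D_{\br}) = o(\br^2)$ and $d(2\br)=o(\br)$. Over $D_R \setminus D_{\br}$, the slice $X_0$ consists of two graphs. By (\ref{decay}) and Lemma \ref{height}(a), the integral of $|\nabla u_\pm|^4$ over this region is at most $C \, d(\br)^4 \, \br^{-2} = o(\br^2)$. Using Dirichlet's principle, we obtain
\[e_0(D_R) \geq \frac{1}{4} \int_{D_R \setminus D_{\br}} |\nabla(u_+-u_-)|^2 - o(\br^2) \geq \frac{\pi \, (h-o(\br))^2}{2\log(R/\br)} - o(\br^2).\]
Since $h/\log(R/\br)=O(\br)$, this contradicts (\ref{upper}). The proof is complete. \\

\section{Application to flows in three-manifolds}

\label{Riemannian}

We now return to the admissible flow $\mu_t$ in $N$. We fix a small radius $\rho_0>0$ such that, for large $j$, the Gaussian density ratios near $(x_j,t_j)$ are at most $3$ at all scales below $\rho_0$. We denote by $P_\rho^j$ the parabolic ball of radius $\rho$ about $(x_j,t_j)$.

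By the avoidance principle, different components of a regular slice have disjoint evolutions. We call a component essential if its evolution never disappears. By Brakke's clearing-out lemma, the area of an essential component is bounded from below. Hence, the number of essential components is non-decreasing and bounded. The genus is non-increasing. Consequently, both are constant at all sufficiently large regular times. The total area of the other components at time $t$ is at most $\delta(N \times [t,\infty))$, which tends to $0$.

\begin{lemma}
\label{topology}
There exists $\varepsilon_2>0$ with the following property. Suppose that $s_j \to 0$, and that $\delta(P_\rho^j) \leq \varepsilon_2 \, \rho^2$ for $s_j<\rho \leq \rho_0$. Then every limit $X$ of the dilations about $(x_j,t_j)$ at scale $s_j$ satisfies (T).
\end{lemma}

\textbf{Proof.}
Let $\Sigma$ be a component of a regular slice $M_t$. Suppose that $|t-t_j| \leq \rho^2$ and $s_j<\rho \leq \varepsilon_2\rho_0$, and that $\Sigma$ has area at least $\frac{1}{4}\rho^2$ in $B_\rho(x_j)$. We claim that, if $\varepsilon_2$ is small, then $\Sigma$ has area at least $\frac{1}{4}(10\rho)^2$ in $B_{10\rho}(x_j)$. Indeed, the dissipation of the evolution of $\Sigma$ is at most $\delta$. If the claim were false, we would obtain in the limit a stationary integral varifold in $\R^3$ whose support meets $\bar{B}_1$, and whose area in $B_{10}$ is at most $25$. This contradicts the monotonicity formula. By iteration, the area of $\Sigma$ is bounded from below by a constant independent of $j$. Hence, $\Sigma$ is essential if $j$ is large.

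Now consider the situation in (T). For large $j$, let $K \subset N$ be a smooth domain which corresponds to $Z_\rho$. By smooth convergence at regular points, the flow meets $\partial K$ transversally in two curves throughout the time interval in question. We may assume that the endpoints of this interval are regular times. At a regular time,
\[{\rm genus}(M_t) = {\rm genus}(M_t \cap K) + {\rm genus}(M_t \setminus K) + b_t.\]
Here, $b_t=1$ if the two curves are connected to each other both inside and outside $K$, and $b_t=0$ otherwise. By Definition \ref{admissible}, each term on the right is non-increasing. The left hand side is constant, so each term is constant.

The two curves cannot become connected inside $K$. Suppose that they cease to be connected inside $K$. Then $b_t=0$ at both times. Thus, the curves lie in one component of the earlier slice, and in two different components of the later one. Each of these contains one of the graphs over $G$, so both are essential. Hence, the number of essential components increases, which is a contradiction. \\

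\textbf{Proof of Theorem \ref{main}.}
We claim that
\begin{equation}
\label{small}
\sup_{0<\rho \leq \rho_0} \rho^{-2} \, \delta(P_\rho^j) \to 0.
\end{equation}
Suppose not. Then, along a subsequence, the supremum exceeds some positive number $\varepsilon \leq \min\{\varepsilon_1,\varepsilon_2\}$. Let $s_j$ be the supremum of all $\rho \leq \rho_0$ with $\delta(P_\rho^j) \geq \varepsilon\rho^2$. Since $\delta(P_{\rho_0}^j) \to 0$, we have $s_j \to 0$. Let $X \in \F$ be a limit of the dilations at scale $s_j$. Then $\delta(\bar{P}_1) \geq \varepsilon$, and $\delta(P_R) \leq \varepsilon R^2$ for all $R>1$.

By Lemma \ref{static}, each blow-down of $X$ is a plane for $t<0$. It remains supported in this plane, with constant multiplicity at almost every time. A drop in the multiplicity would give $\delta(P_R) \geq \pi R^2$ for large $R$, so the blow-down is static. If its multiplicity is one, or if $X$ has a point of Gaussian density $2$, then the rigidity case of the monotonicity formula shows that $X$ is itself a plane at early times. By the same argument, $X$ is then static, which is impossible. Hence, $X$ satisfies (H). By Lemma \ref{topology}, $X$ satisfies (T). Theorem \ref{Liouville} now contradicts the inequality $\delta(\bar{P}_1) \geq \varepsilon$. This proves (\ref{small}).

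Suppose that $(x_j,t_j)$ is a singular point. By Definition \ref{admissible}, its tangent flows are not planes. By Lemma \ref{static}, the supremum in (\ref{small}) is at least $\varepsilon_1$. This proves (i). Moreover, (\ref{small}) shows that the limits in (ii) have no dissipation, so (ii) follows from Lemma \ref{static}. \\

\textbf{Proof of Corollary \ref{eventually.smooth}.}
The first assertion follows from Theorem \ref{main}(i) and the compactness of $N$. The assertion about the area follows, since the area is non-increasing. Finally, suppose that $N$ has negative sectional curvature. Every subsequential limit is also a limit of regular slices with $\int |H|^2 \to 0$. By Lemma \ref{known}, these slices consist of ordered sheets over the limit, away from finitely many points. A two-sided component of the limit has genus at least $2$, so multiplicity three would require $g \geq 6$. Over a one-sided component, the sheets form copies of the orientable double cover, which has genus at least $2$. Hence, multiplicity greater than two would require $g \geq 4$. This proves the assertion.

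\end{document}
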